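\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\V}{\mathbb V}
\newcommand{\ii}{\mathbf i}
\newcommand{\jj}{\mathbf j}
\newcommand{\kk}{\mathbf k}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\less}{\lessapprox}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Nikodym maximal functions associated with spheres of arbitrary codimension}
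\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the critical exponent of the Nikodym maximal function associated with $k$-dimensional spheres in $\R^n$, for every $1\le k\le n-1$. It equals $2n-1$ for circles and $n-k+1$ when $k\ge2$. For spheres of varying radii we obtain the sharp power of $\delta$ in every $L^p$. In particular, Nikodym sets for $k$-spheres have full Hausdorff dimension. The proof adapts to curved objects the quaternionic Monge--Amp\`ere method behind the recent solution of the local smoothing conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $1\le k\le n-1$. By a \emph{$k$-sphere} we mean a round sphere in a $(k+1)$-dimensional affine subspace of $\R^n$. We call a Lebesgue null set $A$ a \emph{Nikodym set for $k$-spheres} if the points lying on some $k$-sphere $S$ with $\mathcal H^k(A\cap S)>0$ form a set of positive outer measure. Such sets always exist. Indeed, the null set of \cite[Theorem 1.1]{CDK} (see \cite{CC} for $n=2$) contains, apart from a great subsphere, a unit hypersphere through each point. Hence it contains almost all of a unit $k$-sphere through each point.

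The corresponding \emph{Nikodym maximal operators} are
\begin{align}
\cN_k^\delta f(x)&=\sup_{S\ni x,\ \rad(S)=1}\ \frac1{|S^\delta|}\int_{S^\delta}|f|,\\
\cS_k^\delta f(x)&=\sup_{S\ni x,\ 1\le\rad(S)\le2}\ \frac1{|S^\delta|}\int_{S^\delta}|f|,
\end{align}
where $S$ runs over $k$-spheres, $0<\delta<1/2$, and $E^\delta$ is the $\delta$-neighborhood of a set $E$. For $k=n-1$, Chang, Dosidis and Kim \cite{CDK} found their $L^p$ norms up to a factor $\delta^{-\epsilon}$. We do the same for $\cS_k^\delta$ in every codimension, and we find the critical exponent of $\cN_k^\delta$. (See Theorems \ref{thm:S} and \ref{thm:N}.)

\subsection{Nikodym maximal functions associated with $k$-spheres}

We first recall what is known. The Nikodym maximal conjecture for lines asserts a bound $C_\epsilon\delta^{-\epsilon}$ on $L^n(\R^n)$. C\'ordoba \cite{Cor} proved it in the plane. In general it is a consequence of the local smoothing conjecture, which was recently proved in all dimensions by OpenAI \cite{OAI}; see the exposition \cite{Wang}.

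For hyperspheres of varying radii, the critical exponent is $3$ in the plane and $2$ in higher dimensions \cite{CDK}. The same exponents govern the maximal function of Kolasa and Wolff \cite{KW,Wolff}. The $L^2$ bound comes from pairwise intersections of annuli, and the $L^3$ bound from a theorem of Pramanik, Yang and Zahl \cite{PYZ}. To our knowledge, no sharp estimate was known for any $k\le n-2$.

We write $A\les B$ for $A\le CB$, and $A\less B$ if $A\le C_\epsilon\delta^{-\epsilon}B$ for every $\epsilon>0$. Put
\[
p_{n,k}=\begin{cases}2n-1,&k=1,\\ n-k+1,&2\le k\le n-1.\end{cases}
\]

\begin{theorem}\label{thm:S}\
\begin{enumerate}[label=(\roman*)]
\item When $k=1$ and $n\ge2$,
\[
\|\cS_1^\delta\|_{L^p(\R^n)\to L^p(\R^n)}\less
\begin{cases}\delta^{\frac12-\frac{2n-1}{2p}},&1\le p\le 2n-1,\\ 1,&2n-1\le p\le\infty.\end{cases}
\]
When $2\le k\le n-1$,
\[
\|\cS_k^\delta\|_{L^p(\R^n)\to L^p(\R^n)}\less
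\begin{cases}\delta^{1-\frac{n-k+1}{p}},&1\le p\le n-k+1,\\ 1,&n-k+1\le p\le\infty.\end{cases}
\]
\item None of these powers of $\delta$ can be improved.
\end{enumerate}
\end{theorem}

Part (i) is reduced to a geometric estimate in Section \ref{sec:reduction}, and part (ii) is proved in Section \ref{sec:lower}. In the plane, fixing the radius lowers the critical exponent from $3$ to $2$ \cite{CDK}. This turns out to be the only case in which it makes a difference.

\begin{theorem}\label{thm:N}
Let $(n,k)\ne(2,1)$. Then $\|\cN_k^\delta\|_{L^p(\R^n)\to L^p(\R^n)}\less1$ if and only if $p\ge p_{n,k}$.
\end{theorem}

Sufficiency follows from $\cN_k^\delta f\le\cS_k^\delta f$, and necessity is shown in Section \ref{sec:lower}. We do not determine the norm of $\cN_k^\delta$ for $p<p_{n,k}$.

\begin{corollary}\label{cor:dim}
Every Nikodym set for $k$-spheres in $\R^n$ has Hausdorff dimension $n$.
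\end{corollary}

\begin{remark}
If $\ell$ is a line in $\R^{n-k+1}$, an inversion takes the plane $\ell\times\R^{k-1}$ to a $k$-sphere. Thus, for $k\ge2$, Theorem \ref{thm:S} contains the Nikodym maximal conjecture for lines in $\R^{n-k+1}$.
\end{remark}

\begin{remark}
Nadjimzadah \cite{Nad} showed that many curved Kakeya problems lift to problems about lines in higher dimensions. Combining a lift of this kind with \cite{OAI} gives a bound for some finite $p$, which is all that Corollary \ref{cor:dim} needs. It does not give the right exponent. For instance, the lift in Section \ref{sec:circles} would by itself yield $2n+1$ for circles, and slicing would then give an exponent about twice $p_{n,k}$ in high codimension.
\end{remark}

\subsection{Quaternionic potentials}

Our proof does not use the results of \cite{OAI}, but it takes several ideas from that work, as presented in \cite{Wang}. These are the two auxiliary real variables attached to each coordinate, the quaternionic Hessian, the background potential of rank one, and the two passages between the scales $\delta$ and $1$, each of which costs a logarithm. Where \cite{OAI} uses a fiberwise energy, we use an obstacle problem and a comparison principle in the manner of Bedford and Taylor \cite{BT1,BT2}.

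Here is the outline. Given a set $E$, we construct a function $W$ on an enlarged space which equals $1$ near $E$ and is superharmonic along quaternionic lines. The comparison principle shows, roughly, that $\{W>\lambda\}$ has measure at most $\lambda^{-N}|E|$, where $N$ is the quaternionic dimension. A background of rank $r$ improves $\lambda^{-N}$ to $\lambda^{r-N}$, but $W$ then remains superharmonic only in the directions annihilated by the background. It remains to attach to every sphere a four-dimensional ``leaf'' that uses only these directions, with $N-r=p_{n,k}$.

Finding these leaves and backgrounds is the main new step. For a $2$-sphere the leaf is curved: it is the Eguchi--Hanson space \cite{EH}, described by a solution of Nahm's equations as in \cite{AJS}. Here $N=n$ and $r=1$. A circle is lifted to lines in $\C^{2n+1}$ which satisfy two quadratic conditions. The first gives a polynomial background, and the second gives a background after a Kelvin transform. Here $N=2n+1$ and $r=2$. Spheres of dimension $k\ge3$ are handled by slicing.

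\subsection*{Organization of the article}
Section \ref{sec:reduction} reduces the upper bounds to Proposition \ref{prop:geom}. Section \ref{sec:hessian} treats the obstacle problem, and Section \ref{sec:leaves} proves a maximal estimate for general leaves. We construct the leaves in Section \ref{sec:examples}, which completes the proof of Proposition \ref{prop:geom}. Section \ref{sec:lower} contains the lower bounds. An estimate for linear elliptic inequalities is deferred to Appendix \ref{app}.

\section{Reduction to a geometric estimate}\label{sec:reduction}

Let $\sigma_S$ denote the normalized surface measure on a sphere $S$. In this section we deduce Theorem \ref{thm:S}(i) and Corollary \ref{cor:dim} from the following.

\begin{proposition}\label{prop:geom}
Let $k\in\{1,2\}$, $n\ge k+1$ and $\delta^n\le\lambda\le1$. Let $E\subset B(0,1)$ be open and let $\{x_i\}_{i\in I}\subset\R^n$ be $\delta$-separated. Suppose that each $x_i$ lies on a $k$-sphere $S_i$ with $\rad(S_i)\in[1/2,2]$ and $\sigma_{S_i}(E)\ge\lambda$. Then
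\[
\delta^n\,\#I\less\lambda^{-p_{n,k}}|E^\delta|.
\]
\end{proposition}

For an open set $E$, let $\cM_kE(x)$ be the supremum of $\sigma_S(E)$ over the $k$-spheres $S\ni x$ with radius in $[1,2]$. This function is lower semicontinuous.

\begin{lemma}\label{lem:sets}
Let $1\le k\le n-1$ and $p=p_{n,k}$. Then $\|\cM_kE\|_p^p\less|E^\delta|$ for every open $E\subset\R^n$.
\end{lemma}

\begin{proof}
First let $k\le2$. In this case we allow all radii in $[1/2,2]$ in the definition of $\cM_k$. Since $\cM_kE(x)$ depends only on $E\cap B(x,5)$, we may assume that $\emptyset\ne E\subset B(0,1)$. Applying Proposition \ref{prop:geom} to a maximal $\delta$-separated subset of $\{\cM_kE>\lambda\}$, we see that this set has measure $\less\lambda^{-p}|E^\delta|$ when $\lambda\ge\delta^n$. Sum over dyadic $\lambda$. The remaining values of $\cM_kE$ contribute $O(\delta^n)\les|E^\delta|$.

Now let $k\ge3$. Let $S\ni x$ be a $k$-sphere of radius $R\in[1,2]$, spanning the affine space $x+P$. Choose a linear subspace $V\subset\R^n$ of dimension $n-k+2$ uniformly at random. Then $V\cap P$ is a uniformly random $3$-dimensional subspace of $P$. Hence $S_V=S\cap(x+V)$ is a $2$-sphere through $x$ of radius $R\sqrt Y$, where $Y$ is the squared length of the projection to $V\cap P$ of the unit normal of $S$ at $x$. The density of $Y$ is a multiple of $y^{1/2}(1-y)^{(k-4)/2}$ on $[0,1]$.

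Consider the measure $\mu=\mathbb E[1_{Y\ge1/4}\,\sigma_{S_V}]$. Both $\mu$ and $\sigma_S$ are invariant under the isometries of $S$ fixing $x$, so they are determined by the distribution of $z=|\cdot-x|^2/(4R^2)$. Under $\sigma_{S_V}$, the variable $z$ is uniform on $[0,Y]$. Under $\mu$ its density is therefore a multiple of
\[
\int_{\max(z,1/4)}^1y^{-1/2}(1-y)^{(k-4)/2}\,dy\ges(1-z)^{(k-2)/2}.
\]
Under $\sigma_S$ its density is a multiple of $(z(1-z))^{(k-2)/2}$. Thus $\sigma_S\les\mu$, and so
\[
\cM_kE(x)\les\mathbb E\big[\cM_2(E\cap(x+V))(x)\big],
\]
where $\cM_2$ is taken inside $x+V$. Since $p_{n-k+2,2}=p_{n,k}$, the lemma follows from the case $k=2$, Jensen's inequality and Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:S}(i)]
The $L^\infty$ norm of $\cS_k^\delta$ is $1$. Its $L^1$ norm is $O(\delta^{k-n})$, because $|S^\delta|\approx\delta^{n-k}$. By interpolation it suffices to treat $p=p_{n,k}$, and by locality we may assume that $f$ is supported in a unit ball and $\|f\|_p=1$.

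Put $f_\delta(y)=\delta^{-n}\int_{B(y,2\delta)}|f|$, so that $f_\delta\les\delta^{-n}$. The average of $|f|$ over $S^\delta$ is $\les\int f_\delta\,d\sigma_S$. Hence, with $E_j=\{f_\delta>2^j\}$,
\[
\cS_k^\delta f\les1+\sum_{0\le j\les\log(1/\delta)}2^j\cM_kE_j.
\]
The left side is supported in a ball of radius $6$. On $E_j^\delta$ we have $f_{2\delta}\ges2^j$, so $|E_j^\delta|\les2^{-jp}$. Now apply Lemma \ref{lem:sets}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dim}]
After rescaling $A$, there are $c>0$ and a set $Y$ of positive outer measure, each point of which lies on a $k$-sphere $S$ of radius in $[1,2]$ with $\sigma_S(A)\ge c$. Cover $A$ by open balls of radii $2^{-j}$, $j\ge2$. Let $N_j$ be the number of balls of radius $2^{-j}$ and $E_j$ their union. Each $y\in Y$ satisfies $\cM_kE_j(y)\ges j^{-2}$ for some $j$. By Lemma \ref{lem:sets}, $|Y|\les_\epsilon\sum_jN_j2^{-j(n-\epsilon)}$. Hence $\dim_HA\ge n-\epsilon$ for every $\epsilon>0$.
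\end{proof}

\section{The quaternionic Hessian}\label{sec:hessian}

\subsection{Notation and basic identities}

Let $\ii,\jj,\kk$ be the quaternion units and identify $\C$ with $\R+\R\ii$. Scalars act on $\HH^N$ from the right. Each vector in $\HH^N$ can be written as $\xi+\jj\eta$ with $\xi,\eta\in\C^N$. This identifies $\HH^N$ with $\C^{2N}$ and gives a meaning to the word holomorphic. Note that $\xi\jj=\jj\bar\xi$, and that $e\mapsto be$ is a complex linear map $\HH\to\HH^N$ for each $b\in\HH^N$. For $Z,Z'\in\C^n$ we write $Z\cdot Z'=\sum_aZ_aZ_a'$, without conjugation.

Let $\V$ be either $\HH^N$ or $(\im\HH)^N$, and let $\pi:\HH^N\to\V$ be the orthogonal projection. We write the points of $\V$ as $X=(x,\eta)\in\R^d\times\C^N$. In the first case $\xi=x$ and $d=2N$; in the second, $\xi=\ii x$ and $d=N$.

The \emph{quaternionic Hessian} of a function $u$ at $X\in\V$ is the quadratic form
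\[
Hu(X)[b]=\Delta_e\big|_{e=0}\,u(X+\pi(be))=\sum_{\alpha=0}^3\nabla^2u(X)\big(\pi(be_\alpha),\pi(be_\alpha)\big),\qquad b\in\HH^N.
\]
Here and below, $(e_\alpha)$ is any orthonormal basis of $\HH=\R^4$. For real $u$, the identity $Hu[be]=|e|^2Hu[b]$ shows that $Hu[b]=b^*Ab$ for a quaternionic Hermitian matrix $A$. Such a matrix has $N$ real eigenvalues, given by the usual min--max formula. Their product is the Moore determinant $\det A$, a homogeneous polynomial of degree $N$ in the entries of $A$; see \cite{Al}. Rank will always mean rank over $\HH$.

A continuous real function $u$ is \emph{plurisubharmonic} (psh) if every function $e\mapsto u(X+\pi(be))$ is subharmonic where it is defined. For $u\in C^{1,1}_{\mathrm{loc}}$ this means that $Hu\ge0$ almost everywhere. The trace of $Hu$ is $\Delta u$, so psh functions are subharmonic.

If $\Lambda:\HH^N\to\C$ is complex linear, write $\re\Lambda(b)=\re(\theta^*b)$ with $\theta\in\HH^N$. Since $\im\Lambda(b)=-\re\Lambda(b\ii)$, we get
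\begin{equation}\label{eq:rankone}
\sum_\alpha|\Lambda(be_\alpha)|^2=2\sum_\alpha\big(\re(\theta^*be_\alpha)\big)^2=2|\theta^*b|^2,\qquad|\theta|=\|\Lambda\|.
\end{equation}

We also need one explicit psh function. For $b=\xi_b+\jj\eta_b$ and $e',e''\in\C$, the $\eta$-component of $b(e'+\jj e'')$ is $\eta_be'+\bar\xi_be''$. The complex Hessian of $\log(|\eta|^2+\delta^2)$ is at least $\delta^2(|\eta|^2+\delta^2)^{-2}$ times the identity. Therefore
\begin{equation}\label{eq:log}
H\log(|\eta|^2+\delta^2)[b]\ge\frac{4\delta^2|b|^2}{(|\eta|^2+\delta^2)^2}.
\end{equation}

The next lemma is known (see \cite{Al}); we include a proof.

\begin{lemma}\label{lem:null}
Let $u,\phi\in C^{1,1}_{\mathrm{loc}}$ on an open subset of $\V$, with $\phi$ compactly supported. Then $\int(\det H(u+\phi)-\det Hu)=0$.
\end{lemma}

\begin{proof}
By a cutoff and mollification, it suffices to show that $\int\det Hu=0$ for $u\in C_c^\infty(\V)$. Write $\det Hu=Q(\nabla^2u,\dots,\nabla^2u)$ with $Q$ symmetric and $N$-linear. The real Hessian $\theta\otimes\theta$, $\theta\in\V$, corresponds to the form $|\theta^*b|^2$. If $\theta_1+\dots+\theta_N=0$, then every real combination of the matrices $\theta_j\theta_j^*$ is singular, and so $Q(\theta_1\otimes\theta_1,\dots,\theta_N\otimes\theta_N)=0$. By Fourier inversion, $\int\det Hu$ is a multiple of the integral of this quantity against $\prod_j\widehat u(\theta_j)$ over $\{\sum_j\theta_j=0\}$.
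\end{proof}

\subsection{An obstacle problem}

Let $\Omega\subset\V$ be an open set which has a smooth psh exhaustion function $\varrho$.

\begin{lemma}\label{lem:obstacle}
For every compact $K\subset\Omega$ there is a compact $K'\subset\Omega$ with the following property. Let $\Psi$ be smooth and psh on $\Omega$, and let $g$ be smooth, supported in $K$, with $0\le g\le1$. Then there is a continuous function $W$ on $\Omega$ such that $g\le W\le1$, the function $\Psi-W$ is psh near $K$, and
\begin{equation}\label{eq:comparison}
\int_{K\cap\{W\ge2\lambda\}}\det H(\Psi+\lambda v)\le\int_{\{g>0\}}|\det H(\Psi-g)|
\end{equation}
for every $\lambda>0$ and every smooth psh function $v$ on $\Omega$ with $-1\le v\le0$ on $K'$.
\end{lemma}

\begin{proof}
We may assume that $\varrho<0$ on $K$. Put $K'=\{\varrho\le3\}$ and $\Omega'=\{\varrho<3\}$. Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Let $\Theta$ be smooth, with $\Theta=0$ on $(-\infty,0]$ and $\Theta''\ge|\chi''|$. Set
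\[
\widetilde\Psi=\Psi+\Theta(\varrho),\qquad\psi=\widetilde\Psi-g,\qquad\underline u=\widetilde\Psi-\chi(\varrho).
\]
Then $\widetilde\Psi$ and $\underline u$ are psh, and $\underline u\le\psi$ with equality where $\varrho\ge2$. Call a psh function on $\Omega$ \emph{admissible} if it is at most $\psi$. Let $u$ be the supremum of the admissible functions and put $W=\widetilde\Psi-u$. Then $g\le W\le1$, and $W=0$ where $\varrho\ge2$.

\emph{Regularity.} Let $u_1,u_2$ be admissible and let $h\in\V$ be small. If $C$ is large in terms of $\psi$, both of the functions
\[
u_1(\cdot+h)-C|h|\qquad\text{and}\qquad\tfrac12\big(u_1(\cdot+h)+u_2(\cdot-h)\big)-C|h|^2
\]
are psh and at most $\psi$ on $\Omega'$. The maximum of either one with $\underline u$ equals $\underline u$ where $2\le\varrho<3$, so it extends to an admissible function. Hence both are at most $u$ on $\Omega'$. Taking suprema, we find that $u$ is locally Lipschitz and semiconcave. As a continuous supremum of psh functions, $u$ is psh, and in particular subharmonic. A semiconcave subharmonic function has locally bounded second derivatives, so $u\in C^{1,1}_{\mathrm{loc}}$.

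\emph{The contact set.} Suppose that $u(X_0)<\psi(X_0)$ and that $u$ has a second order Taylor polynomial $Q$ at $X_0$ with $HQ$ positive definite. Choose $\epsilon>0$ small and then $R>0$ small. The function $Q-\epsilon|X-X_0|^2+\epsilon R^2/2$ is psh, is less than $\psi$ on $B(X_0,R)$, is less than $u$ on the boundary of this ball, and exceeds $u$ at $X_0$. Replacing $u$ on the ball by its maximum with this function contradicts the definition of $u$. Thus $\det Hu=0$ almost everywhere on $\{u<\psi\}$. On $\{u=\psi\}$ we have $W=g$, and $Hu=H\psi$ almost everywhere. Since $\widetilde\Psi=\Psi$ near $K$,
\begin{equation}\label{eq:contact}
\int_{\{W>0\}}\det Hu\le\int_{\{g>0\}}|\det H(\Psi-g)|.
\end{equation}

\emph{Comparison.} Put $u'=\widetilde\Psi+\lambda v$. The set $O=\Omega'\cap\{u'>u\}$ lies in $\{W>0\}$, because $u'-u=W+\lambda v$. Let $\beta$ be smooth and convex, with $\beta=0$ on $(-\infty,0]$ and $\beta'=1$ on $[\lambda,\infty)$. Then $\phi=\beta(u'-u)$ has compact support in $\Omega'$, and almost everywhere
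\[
H(u+\phi)\ge(1-\beta')Hu+\beta'Hu'\ge0.
\]
Outside $O$ we have $H(u+\phi)=Hu$ almost everywhere. On $K\cap\{W\ge2\lambda\}$ we have $\beta'=1$. By Lemma \ref{lem:null},
\[
\int_{K\cap\{W\ge2\lambda\}}\det Hu'\le\int_O\det H(u+\phi)=\int_O\det Hu.
\]
Together with \eqref{eq:contact}, this proves \eqref{eq:comparison}.
\end{proof}

\section{A maximal estimate for leaves}\label{sec:leaves}

\subsection{Backgrounds and leaves}

Let $\Omega$ be as above. A \emph{constraint} is a pair of smooth maps $\varphi:\Omega\to(0,\infty)$ and $Z:\Omega\to\C^n$ such that $Z=0$ on $\{\eta=0\}$ and, with $\Phi=Z\cdot Z$,
\begin{enumerate}[label=(C\arabic*)]
\item $H\varphi=0$ and $H(\varphi\Phi)=0$;
\item at each point, the form $b\mapsto\sum_\alpha|d\Phi(\pi(be_\alpha))|^2$ has rank at most one.
\end{enumerate}
Given constraints $(\varphi_j,Z_j)$, $1\le j\le r$, with $r<N$, we call $\Psi=\sum_j\varphi_j|\Phi_j|^2$ a \emph{background}. By (C1) and the product rule,
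\begin{equation}\label{eq:HPsi}
H\Psi[b]=2\sum_j\varphi_j\sum_\alpha|d\Phi_j(\pi(be_\alpha))|^2.
\end{equation}
So $\Psi$ is psh and $H\Psi$ has rank at most $r$. On compact subsets of $\Omega$ we have $|Z_j|\les|\eta|$, $|\nabla^2\Psi|\les|\eta|^2$ and $|\nabla^3\Psi|\les|\eta|$.

A leaf will be parametrized by $M=(-\infty,-1]\times\Sigma$, with points $z=(t,\omega)$. Throughout, $s=e^t$ and $V_0=\partial_t$. The manifold $\Sigma$, its measure $d\omega$, three further vector fields and a cutoff function $\zeta$ are given by one of two models.
\begin{itemize}
\item[(S)] $\Sigma=SO(3)$ with normalized Haar measure, and $\zeta=1$. Let $f_1,f_2,f_3$ be the columns of $\omega$. Let $D_1,D_2,D_3$ be the left invariant vector fields such that $D_1f_1=0$, $D_1f_2=f_3$, $D_1f_3=-f_2$, and cyclically. Put $V_\alpha=a_\alpha D_\alpha$, where
\[
a_1=\coth|t|,\qquad a_2=a_3=1/\sinh|t|\approx s.
\]
\item[(C)] $\Sigma=\{w\in\C:1/4<|w|<4\}\times\R/2\pi\mathbb Z$ with Lebesgue measure, $\omega=(w,\vartheta)$, and $\zeta=(3-|w|)_+^3(3|w|-1)_+^3$. Put $V_1=\partial_\vartheta$, $V_2=s\,\partial_{\re w}$ and $V_3=s\,\partial_{\im w}$.
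\end{itemize}
Let $L=\sum_{\alpha=0}^3V_\alpha^2$. In both models $L$ is elliptic, $L-\partial_t^2$ is symmetric on $\Sigma$ for each $t$, and
\begin{equation}\label{eq:zeta}
\zeta\in C_c^2(\Sigma),\qquad L\zeta\ge-Cs^2\zeta.
\end{equation}

Fix a background $\Psi$ and a compact set $K_0\subset\Omega$. A \emph{leaf} is a smooth map $F:M\to K_0$ with the following properties.
\begin{enumerate}[label=(L\arabic*)]
\item $LF=0$. At each $z$ there are $b\in\HH^N$ with $|b|\les s$ and an orthonormal basis $(e_\alpha)$ of $\HH$ such that $V_\alpha F=\pi(be_\alpha)$ for all $\alpha$.
\item $F(t,\omega)=(\gamma(\omega),0)+O(s)$ for a continuous map $\gamma:\Sigma\to\R^d$, the \emph{trace} of $F$.
\item $\Phi_j\circ F=0$, and $V_\alpha(Z_j\circ F)=c_{j\alpha}\,Z_j\circ F+O(s^2)$ with bounded complex scalars $c_{j\alpha}(z)$.
\item $H\Psi(F(z))$ has $r$ eigenvalues which are $\ges s^2$.
\end{enumerate}
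In a family of leaves, the implied constants are required to be uniform.

\begin{proposition}\label{prop:leaves}
Let $\{F_i\}_{i\in I}$ be a family of leaves with traces $\gamma_i$. Let $G\subset\R^d$ be open and let $\delta^d\le\lambda\le1$. Suppose that
\[
\int_\Sigma1_G(\gamma_i(\omega))\,\zeta(\omega)\,d\omega\ge\lambda\qquad\text{for all }i,
\]
and that there are $\omega_i\in\Sigma$ with $\zeta(\omega_i)\ge1$ such that the points $\gamma_i(\omega_i)$ are $\delta$-separated. Then
\[
\delta^d\,\#I\less\lambda^{r-N}|G^\delta|.
\]
\end{proposition}

\subsection{Two lemmas}

The vector $b$ in (L1) lies in the kernel of $H\Psi(F(z))$. The first lemma controls how this kernel tilts as we leave the leaf. A bound $O(|\nu|)$ in \eqref{eq:tilt} would not be enough for our purposes.

\begin{lemma}\label{lem:tilt}
There is $c>0$ such that the following holds for every leaf $F$ and $z\in M$. Let $X=F(z)+\nu$ with $|\nu|\le cs$. Then $\Psi(X)\les s^2|\nu|^2$, and $H\Psi(X)$ has $r$ eigenvalues $\ges s^2$. Moreover, there is $b'\in\HH^N$ such that $H\Psi(X)[b']=0$, $|d\Psi_X(\pi(b'e_\alpha))|\les s\Psi(X)$ for all $\alpha$, and
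\begin{equation}\label{eq:tilt}
|b'-b|\les s|\nu|+\frac{|\nu|^2+\Psi(X)^{1/2}}{s}.
\end{equation}
\end{lemma}

\begin{proof}
On the segment from $F(z)$ to $X$ we have $|\eta|\les s$. Hence $|\Phi_j(X)|\les s|\nu|$ and $H\Psi(X)=H\Psi(F(z))+O(s|\nu|)$. This gives the first two claims.

Fix $j$ and put $Z=Z_j(F(z))$, $Z'=Z_j(X)-Z$ and $Y_\alpha=V_\alpha(Z_j\circ F)(z)$. Then $|Z|\les s$ and $|Z'|\les|\nu|$. Differentiating $\Phi_j\circ F=0$ gives $Z\cdot Y_\alpha=0$. By (L1) and (L3),
\[
\tfrac12(d\Phi_j)_X(\pi(be_\alpha))=(Z+Z')\cdot\big(Y_\alpha+O(s|\nu|)\big)=c_{j\alpha}\,Z'\cdot Z+O(s^2|\nu|).
\]
Also $2Z'\cdot Z=\Phi_j(X)-Z'\cdot Z'$, because $Z\cdot Z=0$. So \eqref{eq:HPsi} yields
\[
H\Psi(X)[b]^{1/2}\les s^2|\nu|+|\nu|^2+\Psi(X)^{1/2}.
\]
Let $b'$ be the orthogonal projection of $b$ to the kernel of $H\Psi(X)$. This form has rank at most $r$, so all its nonzero eigenvalues are $\ges s^2$, and \eqref{eq:tilt} follows. Finally, \eqref{eq:HPsi} shows that each $(d\Phi_j)_X$ annihilates $\pi(b'e_\alpha)$. Hence only the factors $\varphi_j$ contribute to $d\Psi_X(\pi(b'e_\alpha))$, and $|b'|\les s$ gives the stated bound.
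\end{proof}

The second lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:harnack}
Fix $\epsilon,C_1>0$, let $\delta$ be small, and put $t_0=\log\delta+1$. Let $U\ge0$ be continuous on $[\log\delta,-1]\times\Sigma$ and locally semiconcave in the interior. Suppose that $LU\le C_1(s^2+\delta^\epsilon)U$ almost everywhere. If $\zeta(\omega_0)\ge1$, then
\[
U(t_0,\omega_0)\ges_{\epsilon,C_1}\frac1{(\log\delta)^2}\int_\Sigma U(t_0,\omega)\zeta(\omega)\,d\omega.
\]
\end{lemma}

\subsection{Proof of Proposition \ref{prop:leaves}}

Fix $0<\epsilon<1/10$. Constants may depend on $\epsilon$, and we may assume that $\delta$ is small. Let $K\subset\Omega$ be a fixed compact neighborhood of $K_0$.

\emph{Step 1: the potential.} Let $G_0=(G\times\{0\})\cap K_0$ and let $C_0$ be a large constant. Choose a smooth function $0\le g\le1$ which equals $1$ on $G_0^{C_0\delta}$, is supported in $G_0^{2C_0\delta}$, and satisfies $|\nabla^2g|\les\delta^{-2}$. Let $W$ be given by Lemma \ref{lem:obstacle} for $\delta^{-4}\Psi$ and $g$. On $\supp g$ we have $|\eta|\les\delta$, so $|\nabla^2(\delta^{-4}\Psi-g)|\les\delta^{-2}$ there. Therefore
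\begin{equation}\label{eq:upper}
\int_{\{g>0\}}|\det H(\delta^{-4}\Psi-g)|\les\delta^{-2N}|\supp g|\les|G^\delta|.
\end{equation}

\emph{Step 2: restriction to a leaf.} We use a quantitative form of the penalization by which viscosity inequalities are restricted to submanifolds (cf.\ \cite{HL}). Fix a leaf $F=F_i$. Put $\delta_1=\delta^{1+2\epsilon}$ and $A=d/\epsilon$. For $z=(t,\omega)$ with $t\ge\log\delta$, define
\[
J(X,z)=1+\frac{|X-F(z)|^2}{\delta_1^2}+\frac{\Psi(X)}{\delta_1^4},\qquad
U_0(z)=\min_{X\in K}\big(W(X)+\delta^{2d}\big)J(X,z)^A.
\]
The function $U_0$ is positive. It is locally semiconcave, being a minimum of functions of $z$ with locally uniform $C^2$ bounds. Taking $X=F(z)$ shows that $U_0\le2$. So any minimizer $X=F(z)+\nu$ satisfies
\begin{equation}\label{eq:min}
J\le2\delta^{-2\epsilon},\qquad|\nu|\le\delta_1J^{1/2}\le2\delta^{1+\epsilon},\qquad\Psi(X)^{1/2}\le\delta_1^2J^{1/2}.
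\end{equation}
In particular, $X$ is an interior point of $K$. Since $s\ge\delta$, Lemma \ref{lem:tilt} applies and gives $b'$ with
\begin{equation}\label{eq:tilt2}
|b'-b|\les\kappa\,\delta_1J^{1/2},\qquad\text{where }\kappa=s+\delta^\epsilon.
\end{equation}

Let $z$ be an interior point at which $U_0$ has a second order Taylor expansion. By Alexandrov's theorem, almost every $z$ has this property. For small $e=\sum_\alpha e^\alpha e_\alpha\in\HH$, set
\[
z(e)=\exp\Big(\sum_\alpha e^\alpha V_\alpha\Big)z,\qquad X(e)=X+\pi(b'e),\qquad J(e)=J(X(e),z(e)).
\]
All derivatives below are taken in $e$ at $e=0$. By (L1), the difference $X(e)-F(z(e))$ has gradient $O(|b'-b|)$ and Laplacian $-LF(z)=0$. By the choice of $b'$, the function $\Psi(X(e))$ has gradient $O(s\Psi(X))$ and Laplacian $0$. Together with \eqref{eq:min} and \eqref{eq:tilt2}, this gives
\begin{equation}\label{eq:J}
|\nabla J|\les\kappa J,\qquad0\le\Delta J\les\kappa^2J.
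\end{equation}

The function $\Gamma(e)=U_0(z(e))J(e)^{-A}$ is at most $W(X(e))+\delta^{2d}$, with equality at $e=0$. Since $(\delta^{-4}\Psi-W)(X(e))$ is subharmonic, the mean value inequality gives
\[
\Delta\Gamma\le\delta^{-4}H\Psi(X)[b']=0.
\]
Expanding $\Delta\Gamma$ and using \eqref{eq:J}, we obtain
\[
LU_0\le C\kappa|VU_0|+C\kappa^2U_0,\qquad\text{where }|VU_0|^2=\sum_\alpha(V_\alpha U_0)^2.
\]
Now let $U=U_0^{1-\epsilon}$, which is also locally semiconcave. Almost everywhere,
\[
LU=(1-\epsilon)U\Big(\frac{LU_0}{U_0}-\epsilon\frac{|VU_0|^2}{U_0^2}\Big)\le C\kappa^2U.
\]
Thus Lemma \ref{lem:harnack} applies to $U$.

If $\gamma_i(\omega)\in G$, then by (L2) and \eqref{eq:min} a minimizer for $z=(t_0,\omega)$ lies in $G_0^{C_0\delta}$, where $W=1$. So $U(t_0,\omega)\ge1$ for such $\omega$. With $z_i=(t_0,\omega_i)$, we conclude that $U(z_i)\ges\lambda/(\log\delta)^2$. Since $\lambda\ge\delta^d$, it follows that
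\[
U_0(z_i)\ges\lambda\delta^{3d\epsilon}.
\]
Let $Q_i$ be the ball of radius $\delta^{1+4\epsilon}$ centered at $F_i(z_i)$. By Lemma \ref{lem:tilt}, $J(X,z_i)\les1$ for $X\in Q_i$. As $\delta^{2d}$ is much smaller than $\lambda\delta^{3d\epsilon}$, the definition of $U_0$ gives
\begin{equation}\label{eq:Wlower}
W\ge2\lambda'\ \text{ on }Q_i,\qquad\text{where }\lambda'=c\lambda\delta^{3d\epsilon}.
\end{equation}

\emph{Step 3: counting.} The balls $Q_i$ have bounded overlap, by (L2) and the separation of the points $\gamma_i(\omega_i)$. For a suitable constant $C$, the psh function
\[
v=\frac{\log(|\eta|^2+\delta^2)-C}{3\log(1/\delta)}
\]
takes values in $[-1,0]$ on $K'$. On $Q_i$ we have $|\eta|\les\delta$. By \eqref{eq:log} and Lemma \ref{lem:tilt}, all eigenvalues of $H(\delta^{-4}\Psi+\lambda'v)$ on $Q_i$ are $\ges\lambda'\delta^{-2}/\log(1/\delta)$, and $r$ of them are $\ges\delta^{-2}$. Now \eqref{eq:comparison}, \eqref{eq:upper} and \eqref{eq:Wlower} yield
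\[
\#I\cdot\delta^{(1+4\epsilon)(d+2N)}\cdot\delta^{-2N}\Big(\frac{\lambda'}{\log(1/\delta)}\Big)^{N-r}\les|G^\delta|.
\]
Since $\epsilon$ is arbitrary, the proposition follows. \qed

\section{Leaves associated with spheres}\label{sec:examples}

We now prove Proposition \ref{prop:geom}. The spheres $S_i$ meet $B(0,1)$, so they all lie in $B(0,5)$. This will make all constants uniform in $i$.

\subsection{Two-dimensional spheres}

Take $\Omega=\V=(\im\HH)^n$ and $\varrho=|X|^2$, so that $N=d=n$. We use the single constraint $\varphi=1$, $Z=\eta$. The function $\Phi\circ\pi=\eta\cdot\eta$ is holomorphic on $\HH^n$. Its restriction to a quaternionic line is therefore holomorphic, hence harmonic, which gives (C1). Condition (C2) is \eqref{eq:rankone}. The background is $\Psi=|\eta\cdot\eta|^2$, and the nonzero eigenvalue of $H\Psi$ is $16|\eta|^2$.

Let $S$ be a $2$-sphere with center $x_0$ and radius $R\in[1/2,2]$. Identify $\R^3$ isometrically with the linear span of $S-x_0$. In model (S), define
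\[
F=x_0\ii+R\,(a_1f_1\ii+a_2f_2\jj+a_3f_3\kk).
\]
In the coordinates $(x,\eta)$ this reads
\[
x=x_0+Ra_1f_1,\qquad\eta=Ra_2(f_2-\ii f_3).
\]
We check that $F$ is a leaf. The coefficients solve Nahm's equations
\[
a_1'=a_2a_3,\qquad a_2'=a_3a_1,\qquad a_3'=a_1a_2.
\]
Put $b=R(a_2a_3f_1\ii+a_3a_1f_2\jj+a_1a_2f_3\kk)$, so that $|b|\les s$. Then $V_0F=b$ and
\[
V_1F=R(a_1a_2f_3\jj-a_1a_3f_2\kk)=\pi(b\ii).
\]
By cyclic symmetry, $V_2F=\pi(b\jj)$ and $V_3F=\pi(b\kk)$. The $\ii$-component of $LF$ is
\[
R\big(a_1''-a_1(a_2^2+a_3^2)\big)f_1=0,
\]
and the other two components vanish in the same way. This proves (L1).

Property (L2) holds with $\gamma=x_0+Rf_1$. On the leaf we have $\eta\cdot\eta=0$ and
\[
V_0\eta=a_1\eta,\qquad V_1\eta=\ii a_1\eta,\qquad|V_2\eta|+|V_3\eta|\les s^2,
\]
which is (L3). Finally, (L4) holds because $|\eta|\approx s$.

The trace $\gamma$ maps $\Sigma$ onto $S$ and takes $d\omega$ to $\sigma_S$. Applying Proposition \ref{prop:leaves} with $G=E$ and $N-r=n-1$ proves Proposition \ref{prop:geom} for $k=2$. \qed

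\subsection{Circles}\label{sec:circles}

Take $\V=\HH^{2n+1}$, so that $N=2n+1$ and $d=4n+2$. Write its points as
\[
X=(q,y)=(q,y_1,y_2)\in\HH\times\HH^n\times\HH^n,\qquad q=w+\jj\tau,\qquad y_l=\xi_l+\jj\eta_l.
\]
Thus $x=(w,\xi_1,\xi_2)$ and $\eta=(\tau,\eta_1,\eta_2)$. Let $\Omega=\{q\ne0\}$. The function $\varrho=|X|^2+|q|^{-4}$ is a psh exhaustion, since $|q|^{-4}$ is subharmonic on $\HH\setminus\{0\}$.

\emph{The background.} Let $\iota(q,y)=(q^{-1},yq^{-1})$, and denote the coordinates of $\iota(X)$ by primes. In particular, $w'=\bar w/|q|^2$ and $\tau'=-\tau/|q|^2$. Define
\[
(\varphi_1,Z_1)=(1,\eta_1),\qquad(\varphi_2,Z_2)=\big(|q|^{-2},\ \tau'\xi_1'+w'\eta_2'\big).
\]
The first pair is a constraint for the same reason as before. As for the second, $\iota$ preserves $\{\eta=0\}$, so $Z_2$ vanishes there. Moreover, $\Phi_2=\widetilde\Phi\circ\iota$ for a holomorphic polynomial $\widetilde\Phi$.

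On a quaternionic line $y=A+Bq$ we have $y'=B+Aq'$. So $\Phi_2$ is a holomorphic, hence harmonic, function of $q'=\bar q/|q|^2$ there. By the Kelvin transform in $\R^4$, both $|q|^{-2}$ and $|q|^{-2}\Phi_2$ are harmonic in $q$ along the line. This proves (C1) in the directions $b=(b_q,b_y)$ with $b_q\ne0$, and then in all directions by continuity.

Next,
\[
d\iota(b)=(\mathcal Ab)\,q^{-1},\qquad\text{where }\mathcal Ab=(-q^{-1}b_q,\ b_y-yq^{-1}b_q).
\]
The map $\mathcal A$ is $\HH$-linear, and $(|q|e_\alpha q^{-1})$ is an orthonormal basis of $\HH$. Let $\theta$ be the vector associated with $d\widetilde\Phi_{\iota(X)}$ in \eqref{eq:rankone}. Then
\begin{equation}\label{eq:second}
\sum_\alpha|d\Phi_2(be_\alpha)|^2=2|q|^{-2}|\theta^*\mathcal Ab|^2,
\end{equation}
which proves (C2). We therefore have a background with $r=2$.

\emph{The leaves.} Let $a,h,\beta\in\C^n$ be bounded, with $a\cdot a=0$ and $|a|\approx1$. In model (C), put $\tau=e^{t+\ii\vartheta}$ and $q=w+\jj\tau$, and define
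\[
F=(q,\ h+aq,\ -\bar h+\bar\beta q).
\]
The quaternions $V_\alpha q/s$ form an orthonormal basis and $Lq=0$. So (L1) holds with $b=s(1,a,\bar\beta)$. Property (L2) holds with
\[
\gamma(\omega)=(w,\ h+aw,\ -\bar h+\bar\beta w).
\]
On the leaf, $\eta_1=\bar a\tau$. Also $y_1'=a+hq'$ and $y_2'=\bar\beta-\bar hq'$, so $\xi_1'=a+hw'$ and $\eta_2'=-h\tau'$. Consequently
\[
Z_1\circ F=\tau\bar a,\qquad Z_2\circ F=\tau'a.
\]
Since $|V_\alpha\tau|\les|\tau|$ and $|V_\alpha\tau'|\les|\tau'|$, this gives (L3).

For (L4), use \eqref{eq:HPsi}, \eqref{eq:rankone} and \eqref{eq:second} to write
\[
H\Psi[b]=|\theta_1^*b|^2+|\theta_2^*b|^2,\qquad\theta_2=2|q|^{-2}\mathcal A^*\theta.
\]
At a point of the leaf, $|\theta_1|,|\theta_2|\les s$. The vector $\theta_1$ has only a $y_1$-component, of length $4|Z_1|\approx s$. Since $\mathcal A$ fixes the vectors with $b_q=0$, the $y_2$-component of $\theta_2$ has length $4|q|^{-2}|w'||Z_2|\approx s$. Thus $\theta_2$ is at distance $\ges s$ from $\theta_1\HH$, and $H\Psi$ has two eigenvalues $\ges s^2$.

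\emph{Lifting the circles.} For $w\ne0$, define
\[
\Pi(w,\xi_1,\xi_2)=\re\frac{\xi_1+\bar\xi_2}{\bar w}\in\R^n.
\]
The trace of the leaf above satisfies
\begin{equation}\label{eq:trace}
\Pi(\gamma(\omega))=\re\beta+\re(a\,w/\bar w).
\end{equation}
As $\arg w$ varies, this point moves at constant speed around a circle with center $\re\beta$ and radius $|a|/\sqrt2$.

For each $i$, consider the points $P=(w_0,\xi_1,\xi_2)$ with $\xi_1=(x_i+\ii u)\bar w_0-\bar\xi_2$. Here $(w_0,\xi_2,u)\in\C\times\C^n\times\R^n$ runs over the points of a $\delta$-grid with $1/2\le|w_0|\le2$ and $|\xi_2|,|u|\le1$. For small $\delta$ there are $\approx\delta^{n-d}$ such points, and they satisfy $\Pi(P)=x_i$. Taken over all $i$, they form a $c\delta$-separated set.

Given such a point $P$, let $x_0$ be the center of $S_i$. Write $S_i=\{x_0+\re(ae^{\ii\phi}):\phi\in\R\}$ with $a\cdot a=0$, and choose the phase of $a$ so that $x_i=x_0+\re(aw_0/\bar w_0)$. Set
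\[
h=\xi_1-aw_0,\qquad\beta=(\bar\xi_2+h)/\bar w_0.
\]
The resulting leaf has $\gamma(w_0,0)=P$, and $\zeta(w_0,0)\ge1$. By \eqref{eq:trace}, $\re\beta=x_0$, so $\Pi\circ\gamma$ parametrizes $S_i$.

For a large constant $C$, let
\[
G=\{(w,\xi_1,\xi_2):\ 1/4<|w|<4,\ \ |\xi_1|,|\xi_2|<C,\ \ \Pi(w,\xi_1,\xi_2)\in E\}.
\]
Each of our leaves satisfies $\int1_G(\gamma)\zeta\,d\omega\ges\sigma_{S_i}(E)\ge\lambda$. Also $|G^\delta|\les|E^\delta|$, because $\Pi$ is Lipschitz near $G$ and is a uniformly nondegenerate affine surjection in $\xi_1$. Proposition \ref{prop:leaves}, applied with $c\delta$ and $c\lambda$, now gives
\[
\delta^d\cdot\delta^{n-d}\,\#I\less\lambda^{2-(2n+1)}|E^\delta|.
\]
This is Proposition \ref{prop:geom} for $k=1$. \qed

\section{Lower bounds}\label{sec:lower}

In this section we prove Theorem \ref{thm:S}(ii) and the necessity in Theorem \ref{thm:N}. Testing on a large ball shows that all the norms are $\ges1$. For the other bounds we find a set $E$ with $|E|\les\delta^\alpha$ such that the maximal function of $1_E$ is $\ges\delta^\kappa$ on a set of measure $\ges\delta^\beta$. The $L^p$ operator norm is then $\ges\delta^{\kappa-(\alpha-\beta)/p}$.

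The examples are listed in Table \ref{table}. The first three extend examples from \cite{CDK}, while the fourth has no planar counterpart. Below, $(y,z)\in\R^k\times\R^{n-k}$ and $C$ is a large constant.

\begin{table}[h]
\renewcommand{\arraystretch}{1.5}
\[
\begin{array}{|l|c|c|c|c|c|}
\hline
\text{name}&\text{operator}&\kappa&\alpha&\beta&\kappa-(\alpha-\beta)/p\\ \hline\hline
\text{tube}&\cS_1^\delta&\frac12&n-\frac12&0&\frac12-\frac{2n-1}{2p}\\ \hline
\text{subsphere}&\cS_k^\delta,\ k\ge2&1&n-k+1&0&1-\frac{n-k+1}p\\ \hline
\text{shell}&\cN_k^\delta,\ k\ge2&\frac12&1+\frac{n-k}2&\frac12&\frac12\big(1-\frac{n-k+1}p\big)\\ \hline
\text{twisted bundle}&\cN_1^\delta,\ n\ge3&\frac18&\frac{n-1}2+\frac{2n-1}8&\frac{n-1}2&\frac18\big(1-\frac{2n-1}p\big)\\ \hline
\end{array}
\]
\caption{Examples for $\cS_k^\delta$ and $\cN_k^\delta$.}\label{table}
\end{table}

\emph{Tube.} Let $E=\{|y|\le\sqrt\delta,\ |z|\le C\delta\}$. Use the circles tangent to the $y$-axis at the origin, with centers $(0,c)$, $1\le|c|\le2$. They cover the set $\{2|z|<y^2+|z|^2<4|z|\}$.

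\emph{Subsphere.} Let $E$ be the $C\delta$-neighborhood of $\{|y|=1/2,\ z=0\}$. Use the $k$-spheres containing this $(k-1)$-sphere, with centers $(0,c)$, $1\le|c|\le3/2$. They cover the set $\{2|z|<|y|^2+|z|^2-1/4<3|z|\}$.

\emph{Shell.} Let $E=\{||y|-1|\le C\delta,\ |z|\le C\sqrt\delta\}$. Use the unit $k$-spheres
\[
\{(y,(h+u)c):\ u\in\R,\ |y|^2+u^2=1\},\qquad c\in\R^{n-k},\quad|c|=1,\quad0\le h\le\sqrt\delta.
\]
The part of such a sphere with $|u|\le\sqrt\delta$ lies in $E$, together with its $\delta$-neighborhood. The spheres cover the set $\{|y|\le1,\ 0\le|z|-\sqrt{1-|y|^2}\le\sqrt\delta\}$.

\emph{Twisted bundle.} Use cylindrical coordinates $(\phi,R,z')$ on $\R^2\times\R^{n-2}$, and start from the unit circle $\{R=1,\ z'=0\}$. An infinitesimal rigid motion can change $R$ by any combination of $\cos\phi$ and $\sin\phi$. Independently, it can change each coordinate of $z'$ by any combination of $1$, $\cos\phi$ and $\sin\phi$. Hence there is a smooth family of unit circles $S_u$, for small $u\in\R^{n-1}$, given by
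\[
(R-1,z')=T(\phi)u+O(|u|^2),\qquad
T(\phi)=\begin{pmatrix}\cos\phi&\sin\phi\\-\sin\phi&2\cos\phi-2\end{pmatrix}\oplus(1-\cos\phi)I_{n-3}.
\]
The $2\times2$ block has determinant $(1-\cos\phi)^2$. For small $\phi$, the singular values of $T(\phi)$ are therefore comparable to $1,\phi^4,\phi^2,\dots,\phi^2$.

Put $\lambda=\delta^{1/8}$. Let $E$ be the set of points with $|\phi|\le\lambda$ for which $(R-1,z')$ is within $C\delta$ of $T(\phi)B(0,\sqrt\delta)$. Since $\lambda^4\sqrt\delta=\delta$,
\[
|E|\les\lambda\cdot\delta^{(n-1)/2}\lambda^4\lambda^{2(n-3)}=\delta^{(n-1)/2}\lambda^{2n-1}.
\]
We have $\cN_1^\delta1_E\ges\lambda$ on the union of the circles $S_u$ with $|u|<\sqrt\delta$. This union has measure $\ges\delta^{(n-1)/2}$, because $T(\phi)$ is invertible near $\phi=\pi$. \qed

\appendix
\section{Proof of Lemma \ref{lem:harnack}}\label{app}

The singular part of the Hessian of a semiconcave function is nonpositive. So $U$ is a locally Lipschitz weak supersolution of the given inequality. Put $T=\log\delta$ and $m(t)=C_2(e^{2t}+\delta^\epsilon)$, where $C_2$ is the sum of $C_1$ and the constant in \eqref{eq:zeta}. Note that $\int_T^{-1}|t|\,m(t)\,dt\les1$.

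Let $h_\pm$ solve $h''=mh$ on $[T,-1]$, with
\[
h_+(T)=0,\quad h_+'(T)=1,\qquad h_-(-1)=0,\quad h_-'(-1)=-1.
\]
By convexity, $h_+(t)\ge t-T$ and $h_-(t)\ge-1-t$. The integral forms of the equation give
\[
h_+(t)\le|T|+\int_T^t|t'|m(t')h_+(t')\,dt',\qquad
\frac{h_-(t)}{|t|}\le1+\int_t^{-1}|t'|m(t')\frac{h_-(t')}{|t'|}\,dt'.
\]
By Gronwall's inequality, $h_\pm\les|T|$. Let $D=[-3,-2]\times\supp\zeta$.

\emph{From scale $\delta$ to scale $1$.} By \eqref{eq:zeta}, the function $\overline U(t)=\int_\Sigma U(t,\omega)\zeta(\omega)\,d\omega$ satisfies $\overline U''\le m\overline U$ in the sense of distributions. The maximum principle on $[t_0,-1]$ gives $\overline U(t)\ge\overline U(t_0)h_-(t)/h_-(t_0)$. Hence
\[
\int_DU\ges\overline U(t_0)/|T|.
\]

\emph{At scale $1$.} The set $D$ is compact and connected. Near it, $L$ is a fixed elliptic operator and the potential is bounded. The weak Harnack inequality \cite[Theorem 8.18]{GT}, applied along chains of balls, gives $\min_DU\ges\int_DU$.

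\emph{From scale $1$ to scale $\delta$.} By \eqref{eq:zeta}, the function $\phi=h_+(t)\zeta(\omega)$ satisfies $L\phi\ge C_1(s^2+\delta^\epsilon)\phi$. It vanishes on the boundary of $(T,-2)\times\{\zeta>0\}$, except at $t=-2$, where it is $O(|T|)$. The maximum principle gives $U\ges|T|^{-1}\phi\,\min_DU$ on this region. Since $\phi(t_0,\omega_0)\ge1$,
\[
U(t_0,\omega_0)\ges|T|^{-1}\min_DU\ges|T|^{-2}\,\overline U(t_0),
\]
as claimed. \qed

\end{document}
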